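# GOE statistics and the Cauchy law for the K-matrix on random covers of closed hyperbolic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cut a closed hyperbolic surface along $k\ge2$ curves and glue $N$ copies by random permutations. We prove that, as $N\to\infty$, the Laplacian obeys the three basic predictions of quantum chaos. Its eigenvalues converge to the GOE process $\mathrm{Sine}_1$, its eigenfunctions converge to Gaussian waves, and its $K$-matrix converges to the $\beta=1$ matrix Cauchy law. The statements are averaged over an interval of regular energies. Every base surface has such an interval, and suitable bases have them at arbitrarily high energy.

## 1. Introduction

Random matrix theory makes three predictions for a chaotic system with time-reversal symmetry.

- The eigenvalues, on the scale of their mean spacing, form the process $\mathrm{Sine}_1$ [BGS].
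- The eigenfunctions are Gaussian waves [Be].
- The scattering matrix follows the Poisson kernel [MPS]. Equivalently, the $m\times m$ matrix $K=W^T(E-H)^{-1}W$, centred and scaled, has the Cauchy density $\propto\det(1+K^2)^{-(m+1)/2}$.

### Previous results

Brouwer [Br] conjectured that the Cauchy law is universal. Fyodorov, Khoruzhenko and Nock [FKN] proved this for unitarily invariant random matrices and left $\beta=1$ open. See [FN] for partial results on the GOE and [AW] for $m=1$.

For random regular graphs of fixed degree, convergence to $\mathrm{Sine}_1$ was recently proved by OpenAI [OA] and by He, Huang and Wang [HHW]. Both use the local law of Huang and Yau [HY] and the entropy method of Backhausz and Szegedy [BS]. These two inputs have been extended to other graphs in [HX] and [DM].

For random hyperbolic surfaces, Rudnick [Ru], Rudnick–Wigman [RW] and Naud [Na] found GOE fluctuations for smoothed counting functions, in windows containing unboundedly many eigenvalues; see also [Mo]. Kim and Tao [KT] obtained polynomial eigenvalue estimates. We know of no result identifying the statistics at the scale of the mean spacing in any model of random hyperbolic surfaces.

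### The model

Let $M$ be a closed connected Riemannian manifold of dimension at least two. Fix $k\ge2$ disjoint closed connected two-sided hypersurfaces with connected complement. Every orientable closed hyperbolic surface has such a system.

Cutting along them gives a manifold $B$ with $2k$ boundary components, the *ports* $\pm1,\dots,\pm k$. Take $N$ copies $B_x$, the *sheets*, and independent uniform permutations $\pi_1,\dots,\pi_k$. Glue port $j$ of $B_x$ to port $-j$ of $B_{\pi_j(x)}$. The result is an $N$-fold cover $X_N$ of $M$. A glued pair of ports is a *seam*.

The same construction over the free group $\Gamma=F_k$, with identity $o$, gives an infinite cover $X$. Each sheet $x$ of $X_N$ determines a map $X\to X_N$ taking $B_o$ to $B_x$, and hence a *lift* of functions. Let $\Delta\ge0$ be the Laplacian, and let $G(z)$ and $G_N(z)$ denote $(\Delta-z)^{-1}$ on $X$ and on $X_N$.

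A unitary representation $\pi$ of $\Gamma$ is *tempered* if it is weakly contained in the regular representation. An *equivariant solution* is a function $u$ from $X$ to the space of $\pi$ with $u(gy)=\pi(g)u(y)$ and $\Delta u=Eu$. Its *covariance* is the kernel $(u(y),u(y'))$.

**Definition.** An open interval $I$ containing no eigenvalue of $M$ is *regular*, and so are its points, if the following hold for some $\eta_0>0$ and $\vartheta<1$.

- **(R1)** For $\kappa\in C_c^\infty(X)$, the operator $\kappa G(z)\kappa$ extends norm-continuously to $I+i[0,\eta_0]$. Also $\operatorname{Im}G(E)\ne0$ for $E\in I$.
- **(R2)** On that set, the supremum $\|G(z)\|_g$ of the modulus of the kernel over $B_o\times B_g$ satisfies $\|G(z)\|_g\le C\vartheta^{|g|}$ and $\sum_{|g|=l}\|G(z)\|_g^2\le C$, for $|g|,l\ge2$.
- **(R3)** For $E\in I$, every equivariant solution in a tempered representation has covariance proportional to $\operatorname{Im}G(E)$.

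These are conditions on the deterministic manifold $X$. The last one excludes hidden symmetries. The density of states per sheet is $\rho(E)=\pi^{-1}\int_{B_o}\operatorname{Im}G(E;y,y)\,dy$.

### Results

Let $\lambda_\alpha$ be the eigenvalues of $X_N$, with orthogonal real eigenfunctions normalised by $\|\psi_\alpha\|^2=N$. Put
$$\xi_N(E)=\sum_\alpha\delta_{N\rho(E)(\lambda_\alpha-E)}.$$
We normalise $\mathrm{Sine}_1$ to have intensity one.

**Theorem 1.** Let $J$ be a compact interval of regular energies, of positive length.

**(a) Eigenvalues.** For every bounded, vaguely continuous function $F$ of point configurations,
$$\frac1{|J|}\int_JF(\xi_N(E))\,dE\longrightarrow\mathbb E\,F(\mathrm{Sine}_1)\quad\text{in probability.}$$

Now choose $E\in J$ and $m$ sheets uniformly and independently.

**(b) K-matrix.** Let $\chi$ be real, smooth and supported in the interior of $B$. Suppose $\mathsf g(E)=\langle\chi,G(E)\chi\rangle$ has positive imaginary part on $J$. Let $\chi_1,\dots,\chi_m$ be the copies of $\chi$ in the chosen sheets, and let $K_N=(\langle\chi_a,(E-\Delta)^{-1}\chi_b\rangle)_{a,b\le m}$. Then $(K_N+\operatorname{Re}\mathsf g(E))/\operatorname{Im}\mathsf g(E)$ converges in law to the density $\propto\det(1+K^2)^{-(m+1)/2}$.

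**(c) Eigenfunctions.** Mark each point of $\xi_N(E)$ with the $m$ lifts of its eigenfunction. Jointly with $E$, this process converges in law to $\mathrm{Sine}_1$ marked with independent centred Gaussian fields of covariance $\operatorname{Im}G(E)/(\pi\rho(E))$.

**Theorem 2.**

**(a)** For every $M$ and every system of cuts, some interval $(\lambda_*,\lambda_*+\delta)$ consists of regular energies. Here $\lambda_*$ is the bottom of the spectrum of $X$.

**(b)** Every $E>1/4$ outside a discrete set is regular for some closed hyperbolic surface of genus two.

Thus every orientable closed hyperbolic surface has covers with GOE statistics in an energy interval. The limit is that of large volume at bounded energy. We do not treat the high-energy limit on one surface, Weil–Petersson surfaces, or the uniform measure on all covers. We also do not claim that all energies are regular.

### Method

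A seam carries infinitely many modes. So the finite-dimensional entropy inequalities and finite-rank identities used for graphs are unavailable, and no suitable local law was known.

Section 3 proves Gaussianity by a decoding argument that does not depend on dimension. Section 4 deduces a local law from it on all scales above the mean spacing. Section 5 proves the Cauchy law by symmetry and reads off $\mathrm{Sine}_1$ from the $K$-matrix.

Several ideas have precedents. Adding Gaussian noise to eigenvectors is from [BS]. Switching is combined with the orthogonal invariance of Gaussian eigenvectors in [OA, HHW]. Energy averaging is used as in [MPS, AW]. The link between Cauchy matrices and the sine process is in [BO] for $\beta=2$. The proof of Theorem 2(a) follows Lalley's analysis of random walks on free groups [La].

## 2. Preliminaries

We use three known results.

- **Haagerup's inequality** [Ha]. In a tempered representation, $\|\sum_{|g|=l}a_g\otimes\pi(g)\|\le(l+1)(\sum\|a_g\|^2)^{1/2}$. Operator coefficients reduce to scalar ones by domination in the regular representation.
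- **Strong convergence** [BC]. For each element of $\mathbb C[\Gamma]$, its norm in the random permutation representation, restricted to vectors of sum zero, converges in probability to its norm in the regular representation.
- **The weak type inequality.** For a finite signed measure $\mu$, the set of real $e$ with $\sup_{\eta>0}|\int(\lambda-e-i\eta)^{-1}d\mu(\lambda)|>t$ has length at most $C\|\mu\|/t$.

Fix a regular $E$, and write $G=G(E)$ and $\Phi=\operatorname{Im}G$. Test functions are real, smooth and compactly supported. The pairing $\langle\cdot,\cdot\rangle$ is bilinear, and $A(\chi,\chi')=\langle\chi,A\chi'\rangle$. For $\chi$ supported in the interior of $B$, its copy in sheet $x$ is $\chi_x$. A *solution* satisfies the eigenvalue equation, with no growth condition. We use elliptic regularity freely, in particular to extend (R1) and (R2) to derivatives.

### The space of waves

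The kernel $\Phi$ is smooth, positive semidefinite, and a solution in each variable. Let $H$ be the real Hilbert space obtained by completing the test functions in the seminorm $|\chi|=\Phi(\chi,\chi)^{1/2}$. The solutions $\Phi h$, $h\in H$, are called *waves*.

A compactly supported distribution acts on solutions like some test function, which can be chosen to vanish near finitely many given seams. To see this, use $\kappa\varphi=(\operatorname{Re}G)[\Delta,\kappa]\varphi$ with a large cutoff $\kappa$. Such distributions therefore define elements of $H$. By unique continuation, the test functions in one sheet are dense in $H$, and so are the functionals of the Cauchy data at one seam.

The representation of $\Gamma$ on $H$ is tempered, since $\Phi$ is a limit of the positive operators $\operatorname{Im}G(E+i\eta)$. It is infinite dimensional, since $\Phi$ decays. If $A\ge0$ commutes with $\Gamma$, then (R3) applies to $y\mapsto A^{1/2}\delta_y$. Hence
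$$\text{every bounded symmetric operator on $H$ commuting with $\Gamma$ is scalar.}\tag{1}$$

### Seams

A seam $c$ has a $-$ side, which meets it in a port $j>0$, and a $+$ side. Cauchy data are pairs (value, normal derivative), with the normal pointing to the $+$ side. Let $\|\cdot\|_c$ be their $L^2$ norm, and put
$$\omega\big((f,f'),(h,h')\big)=\int_c(fh'-f'h).$$
For smooth data $a$, the layer potential $\mathcal S_ca(y)=\omega(a,G(y,\cdot))$ is a solution off $c$ with jump $a$. Write $Pa$ for its data on the $+$ side. Its data on the $-$ side are then $Pa-a$.

For $\operatorname{Im}z>0$, the operator $P$ projects onto the data of $L^2$ solutions on the $+$ side, along those on the $-$ side. In the limit $z\to E$ we still have $P^2=P$, and $\omega$ vanishes on the ranges of $P$ and of $1-P$.

For a smooth kernel $D$, let $\widehat Da$ be the data of $y\mapsto\omega(a,D(y,\cdot))$. Put $\Sigma=\widehat\Phi=\operatorname{Im}P$. Since $\bar P=P-2i\Sigma$ is also a projection,
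$$P\Sigma+\Sigma P-\Sigma=2i\Sigma^2.\tag{2}$$

Write $d(x,c)=l$ if $c$ is the $l$-th seam on the path from sheet $x$. Beyond $c$, the function $G\chi_x$ is $\pm\mathcal S_c$ of its own data. By (R2),
$$\|G\chi_x\|_c\le C\vartheta^{d(x,c)},\qquad\sum_{d(x,c)=l}\|G\chi_x\|_c^2\le C,\qquad\sum_{c':\,d(c,c')=l}\|\mathcal S_c\|_{c\to c'}^2\le C\quad(l\ge1).\tag{3}$$
The middle sum may run over $c$ or over $x$.

For $z=E+i\eta$ and a test function $\ell$, Bessel's inequality gives the Ward bound
$$\sum_x|G(z)(\ell,\chi_x)|^2\le\eta^{-1}\|\chi\|^2\operatorname{Im}G(z)(\ell,\ell).\tag{4}$$
Every $G(z)\chi_x$ is a solution in a fixed collar of $c$. Summing (4) over a rapidly weighted basis of the collar therefore gives, for a cutoff $\kappa$ near $c$,
$$\sum_x\|G(z)\chi_x\|_{H^1(c)}^2\le C\eta^{-1}\|\kappa\operatorname{Im}G(z)\kappa\|,\tag{5}$$
where the norm on the left is that of the Cauchy data. Both bounds also hold on $X_N$.

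**Lemma 3.** At some seam, $\Sigma^2\ne0$. Equivalently, $\omega$ does not vanish on the data of waves.

*Proof.* The equivalence holds because $\omega(\Sigma a,\Sigma b)=-\omega(a,\Sigma^2b)$ and the range of $\Sigma$ is dense in the data of waves.

Take $\chi$ in $B_o$ with $|\chi|=1$, and let $v_x=G(E+i\eta)\chi_x$. Then $\eta\|v_o\|^2\to1$, while each level $|x|=l$ carries squared norm at most $C$. Hence $\sum_x|x|\,\|v_o\|_{B_x}^2\gtrsim\eta^{-2}$.

By Green's formula, $|\omega(\bar v_o,v_o)|$ at a seam is $2\eta$ times the squared norm of $v_o$ beyond it. Sum over seams and translate each to one of $k$ fixed seams. For one of these, $c$, and a sequence $\eta\to0$, we get
$$\eta\sum_x|\omega(\bar v_x,v_x)|\gtrsim1.$$

Let $\Pi$ be the orthogonal projection onto the closed complex span of the data of waves at $c$. By (4), $\limsup\eta\sum_x|\ell(v_x)|^2\le C|\ell|^2$ for each functional $\ell$ of the data. By (5) and the compactness of $H^1\subset L^2$, this gives $\eta\sum_x\|(1-\Pi)v_x\|_c^2\to0$, while $\eta\sum_x\|v_x\|_c^2$ stays bounded. So $\omega$ cannot vanish on the range of $\Pi$. ∎

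From now on $P$ and $\Sigma$ refer to such a seam $c_0$, located at port $j$ of $B_o$.

## 3. Approximate eigenfunctions are Gaussian

**Proposition 4.** Let $\psi_N:X_N\to\mathbb R^r$ be random functions, depending in any way on $X_N$ and on further randomness. Suppose that $\|\psi_N\|^2/N$ is tight and that $\psi_N$ has spectral support in $[E-o(1),E+o(1)]$. Let $\mu_N$ be the empirical law of its $N$ lifts in $C^\infty(X)^r$. Then $\mu_N$ is tight, and every limit in law is almost surely a centred Gaussian measure with covariance $\mathsf C\otimes\Phi$ for some matrix $\mathsf C$.

The idea is that non-Gaussianity produces a second solution $u$. We recover $u$ from either side of a cut seam, using data too noisy to reveal how the cuts were glued. This forces $u=0$.

*Proof.* **Step 0: reduction.** Tightness follows from elliptic regularity. Take a point $(\mu,C_0)$ in the support of a subsequential limit of $(\mu_N,\|\psi_N\|^2/N)$. There are events of probability $e^{-o(N)}$ on which the following hold uniformly: $\mu_N\to\mu$, $\|\psi_N\|^2\le(C_0+1)N$, strong convergence, and all but $o(N)$ sheets have tree neighbourhoods of any fixed radius. We condition on these events.

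Let $\psi$ have law $\mu$. It is a stationary random solution with locally finite second moments. Strong convergence, applied to bounded continuous functions of the lifts, shows that the representation on $L_0^2(\mu)$ is tempered. This remains true after adjoining i.i.d. variables indexed by sheets, since that adds a multiple of the regular representation.

The mean of $\psi$ descends to $M$, so it vanishes. By (R3), applied to complex combinations of the components, the covariance of $\psi$ is $\mathsf C\otimes\Phi$.

Fix test functions in $B_o$: an $\mathbb R^r$-valued $\chi$ and a scalar $\chi'$. Pairings of vector-valued functions are summed over components. Let $f(t)$ be $\sin\tau t$ or $\cos\tau t$, and put
$$t_x=\langle\psi,\chi_x\rangle,\qquad Z_x=f(t_x)-\mathbb Ef(t_o)-t_x\,\mathbb Ef'(t_o).$$
The Laplacian is self-adjoint on equivariant $L_0^2$-valued functions, with the norm taken over $B_o$. Let $u$ be the projection of $\sum_xZ_x\chi'_x$ onto its $E$-eigenspace.

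It suffices to show that $u=0$. Indeed, the components of $\psi$ lie in that eigenspace and $\chi'$ is arbitrary, so we then get $\mathbb E[t_oZ_o]=0$. This is the differential equation for a Gaussian characteristic function. Hence $t_o$ is Gaussian for every $\chi$, and $\psi$ is Gaussian by density in $H$.

**Step 1: a one-sided formula for $u$.** Fix a test function $\chi^+$ on the $+$ side of $c_0$, and let $z=E+i\eta$. For a centred stationary process $Z'$, define
$$TZ'=\sum_{x\text{ on the }-\text{ side}}w_xZ'_x,\qquad w_x=-i\eta\,G(z)(\chi'_x,\chi^+).$$
By (R2) and (4), $|w_x|\le C\eta\vartheta^{|x|}$ and $\sum|w_x|^2\le C\eta$. Let $T_R$ be the sum restricted to $|x|\le R$. For fixed $\eta$, the Combes–Thomas estimate and Haagerup's inequality give $T_R\to T$ in operator norm.

Let $u_\eta=-i\eta(\Delta-z)^{-1}\sum_xZ'_x\chi'_x$. At $c_0$, the quantity $\omega(G(z)\chi'_x,G(z)\chi^+)$ equals $G(z)(\chi'_x,\chi^+)$ for $x$ on the $-$ side and vanishes otherwise. Thus $TZ'=\omega(u_\eta,G(z)\chi^+)$. The spectral theorem now gives
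$$\|TZ'\|_2\le C\|Z'_o\|_2\ \text{ uniformly in }\eta,\qquad TZ\to\langle\mathcal S_{c_0}u,\chi^+\rangle\ \text{ in $L^2$ as }\eta\to0.\tag{6}$$

**Step 2: a noisy estimate of $t_x$.** Let $v_x=\operatorname{Re}G\chi_x$. Let $\omega_c^x$ be the form $\omega$ at $c$ with the normal pointing towards $x$. By Green's formula,
$$t_x=\sum_{d(x,c)=l}\omega_c^x(\psi,v_x)\qquad\text{for every }l\ge1,$$
and each term is the sum of the $2k-1$ terms immediately beyond it.

Fix $\varepsilon_0\in(0,\frac12)$, $s>1$ and an integer $n$. Cut each seam independently with probability $\varepsilon=\varepsilon_0/n$. Attach to each port of each sheet an independent white noise on $L^2$ Cauchy data. Let $\mathbf 1_{x,c}$ indicate that no seam from $x$ up to and including $c$ is cut. Let $\mathsf n_{x,c}$ be the noise at the port of $c$ farther from $x$. Define
$$\hat t_x=\frac1n\sum_{d(x,c)\le n}\mathbf 1_{x,c}\,\omega_c^x(\psi,v_x),\qquad\gamma_x=\frac s{\sqrt n}\sum_{d(x,c)\le n}\omega_c^x(\mathsf n_{x,c},v_x),\qquad\sigma_x=\hat t_x+\gamma_x.$$

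Given $\psi$, the sums $(1-\varepsilon)^{-l}\sum_{d(x,c)=l}\mathbf 1_{x,c}\,\omega_c^x(\psi,v_x)$ form a martingale in $l$ started at $t_x$. By (3), its increments have mean square at most $C\varepsilon$ for $l\le n$. Hence
$$\|\hat t_x-t_x\|_2\le C\sqrt{\varepsilon_0}.\tag{7}$$

The Gaussian process $\gamma$ is independent of $\hat t$ and satisfies
$$|\mathbb E\gamma_x\gamma_{x'}|\le Cs^2(l+1)\vartheta^l,\qquad l=d(x,x').\tag{8}$$
Indeed, only seams off the path from $x$ to $x'$ contribute. Group them by the first seam $c$ leaving that path and by their depth behind $c$. By (3), each of the $O((l+1)n)$ groups contributes at most $Cs^2n^{-1}\|G\chi_x\|_c\|G\chi_{x'}\|_c\le Cs^2n^{-1}\vartheta^l$.

**Step 3: decoding at a cut.** Put
$$F(t)=e^{\tau^2\operatorname{Var}(\gamma_o)/2}f(t)-\mathbb Ef(\hat t_o)-t\,\mathbb Ef'(\hat t_o).$$
Averaging $F(\sigma_x)$ over the noise gives the process $\hat Z_x$, defined like $Z_x$ with $\hat t$ in place of $t$. We have $|F'|,|F''|\le C_s$, uniformly in $n$. The essential point is that $F'(\sigma_x)$ is *centred*. We make three comparisons.

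*(i) Error in the signal.* By (6) and (7), $\|T\hat Z-TZ\|_2\le C\sqrt{\varepsilon_0}$, with $C$ independent of $s$.

*(ii) Noise.* The Gaussian Poincaré inequality gives
$$\|T_RF(\sigma)-T_R\hat Z\|_2^2\le\sum_{|x|,|x'|\le R}w_x\bar w_{x'}\,\mathbb E[\gamma_x\gamma_{x'}]\,\mathbb E[F'(\sigma_x)F'(\sigma_{x'})].$$
By Haagerup's inequality, the last factor has $\ell^2$ norm at most $C_s(l+1)$ on the sphere of radius $l$. By (8) and Haagerup's inequality again, the product of the two covariances is a convolution kernel of norm at most $C_s\sum_l(l+1)^3\vartheta^l$. So the right side is at most $C_s\eta$.

*(iii) Cutting $c_0$.* Forcing $c_0$ to be cut replaces $\sigma_x$ by $\sigma_x-\beta_x$, where $\beta_x$ is the part of $\hat t_x$ coming from $c_0$ and beyond. Let $a_x$ be the data of $G\chi_x$ at $c_0$. Beyond $c_0$ we have $v_x=\operatorname{Re}\mathcal S_{c_0}a_x$. So, for $|x|\le R$ and $n\to\infty$, we have $\beta_x-L(a_x)\to0$ in probability, where
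$$L(a)=\frac1n\sum_{c\text{ beyond }c_0,\ d(o,c)\le n}\mathbf 1_{o,c}\,\omega_c^o(\psi,\operatorname{Re}\mathcal S_{c_0}a).$$
The martingale argument of Step 2, now with values in the dual of the $L^2$ data and using the last bound in (3), gives $\mathbb E\|L\|^2\le C$.

By Taylor's formula, $\sum_{|x|\le R}w_x[F(\sigma_x-L(a_x))-F(\sigma_x)]$ has modulus at most
$$\|L\|\,\Big\|\sum_{|x|\le R}F'(\sigma_x)\,w_x\otimes a_x\Big\|+C_s\|L\|^2\sum_x|w_x|\,\|a_x\|^2,$$
where the tensor product is real. Recall that $|w_x|\le C\eta\vartheta^{|x|}$ and $\sum_{|x|=l}\|a_x\|^2\le C$. With Haagerup's inequality for the first term, both terms have mean at most $C_s\eta$.

With $c_0$ cut, define the output $O^-=T_RF(\sigma-\beta)$. Set $O^-=0$ if another seam within distance $R+1$ is cut; this has vanishing probability as $n\to\infty$. Let $n\to\infty$, then $R\to\infty$, then $\eta\to0$. The three comparisons and (6) give
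$$\limsup\ \mathbb E\min\big(1,|O^--\langle\mathcal S_{c_0}u,\chi^+\rangle|\big)\le C\sqrt{\varepsilon_0},\tag{9}$$
with $C$ independent of $s$. In the same way, for $\chi^-$ on the $-$ side, an output $O^+$ computed from the $+$ side approximates $\langle\mathcal S_{c_0}u,\chi^-\rangle$.

**Step 4: the two outputs are nearly independent.** Cut the seams of $X_N$ independently with probability $\varepsilon$. At each port of each sheet, observe the data of $\psi_N$ plus $s\sqrt n$ times white noise.

At every cut port of type $\pm j$, compute the output above from the cut manifold and these observations. Use fresh noise for ports hidden behind cuts, and output zero if the visible neighbourhood is not a tree. This computation does not use how the cut ports were paired.

Let $\phi^\pm$ be bounded Lipschitz functions. Let $V_N$ be the empirical covariance of $\phi^-(O^-)$ and $\phi^+(O^+)$ over the cut seams of type $j$. By locality and the law of large numbers, $V_N$ converges in probability to the covariance $V$ of the corresponding variables in Step 3.

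Let $\mathbb Q$ be the law under which $X_N$ is unconditioned and the observations are pure noise. The relative entropy of the true law with respect to $\mathbb Q$ is at most $o(N)+CN/(s^2n)$.

Under $\mathbb Q$, the pairing of the cut ports is uniform given all the outputs. Azuma's inequality for random permutations gives $\mathbb Q(|V_N|>\delta)\le3e^{-\delta^2\varepsilon N/C}$. If $|V|>\delta$, this event has true probability tending to one. The entropy inequality then forces $\delta^2\varepsilon\le C/(s^2n)$. Hence
$$|V|\le\frac C{s\sqrt{\varepsilon_0}}.$$

Combine this with (9), and let $s\to\infty$ and then $\varepsilon_0\to0$. We conclude that $\langle\mathcal S_{c_0}u,\chi^+\rangle$ and $\langle\mathcal S_{c_0}u,\chi^-\rangle$ are independent.

**Step 5: conclusion.** Since $u$ is centred, Step 4 gives $\mathbb E[Pu\otimes(1-P)u]=0$. By (R3), $u$ has covariance $\mathsf c\,\Phi$ for some $\mathsf c\ge0$, so $\mathsf c\,\Sigma a=\mathbb E[u\,\omega(a,u)]$. As $\omega$ vanishes on the range of $P$,
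$$\mathsf c\,P\Sigma Pa=\mathbb E\big[Pu\ \omega(Pa,(1-P)u)\big]=0.$$
Likewise $\mathsf c\,(1-P)\Sigma(1-P)=0$. Multiplying (2) on the right by $P$ and by $1-P$ gives $\mathsf c\,\Sigma^2=0$. By Lemma 3, $\mathsf c=0$, so $u=0$. ∎

## 4. The local law

### A priori bounds

The neighbourhoods of $m$ uniform sheets look like $X^{(m)}$, the disjoint union of $m$ copies of $X$. With probability tending to one, this holds up to a radius tending to infinity. There
$$D_N(z)=G_N(z)-G(z)$$
is a smooth symmetric kernel and a solution in each variable.

By finite propagation speed, local blocks of $f(\Delta)$ on $X_N$ and on $X^{(m)}$ differ by $o(1)$ in norm for each $f\in C_0(\mathbb R)$. Also $N^{-1}\operatorname{Tr}f(\Delta)\to\int f\rho$ in mean, for $f$ supported near $E$. Choose $\delta_N\to0$ so slowly that these errors remain $o(\delta_N)$ for the functions below, which vary on scale $\delta_N$. One choice works for all $E\in J$. Let $E_N$ be uniform on $[E-\delta_N,E+\delta_N]$.

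**Lemma 5.** Every local $C^l$ norm of $D_N(E_N+i\eta)$, maximised over $0<\eta\le\delta_N$, is tight. The kernel tends to zero for $\eta\in[\delta_N/2,\delta_N]$. For a finite sum $q=\sum_i\pm\chi_i\otimes\chi_i$,
$$\limsup_N\ \mathbb P\Big(\sup_{0<\eta\le\delta_N}|D_N(E_N+i\eta)(q)|>t\Big)\le\frac Ct\sum_i|\chi_i|^2.\tag{10}$$

*Proof.* The second claim follows from the choice of $\delta_N$.

The function $D_N(z)(q)$ is the Stieltjes transform of a difference of spectral measures. Split it with a cutoff equal to one within $2\delta_N$ of $E$ and zero beyond $3\delta_N$. The outer part contributes $o(1)$. The inner part has total variation at most $C\delta_N(\sum|\chi_i|^2+o(1))$. The weak type inequality gives (10).

These estimates are uniform over $L^2$-normalised functions supported in a fixed compact set. Hence $\mathbb E\sup_\eta|D_N(\chi,\chi')|^{1/2}\le C$ for such functions, on the event that the neighbourhoods are trees. Expanding in a basis gives tightness in a negative Sobolev norm, and ellipticity gives it in $C^l$. ∎

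The same argument shows that $N^{-1}\sum_{|\lambda_\alpha-E|\le1}\operatorname{Im}(\lambda_\alpha-E_N-i\eta)^{-1}$, maximised over $\eta\le\delta_N$, is tight.

### Switching

Choose uniform sheets $x_1,x_2$, and let $c_1,c_2$ be the seams at their ports $j$. Exchanging $\pi_j(x_1)$ and $\pi_j(x_2)$ gives a manifold $X'_N$ with new seams $c'_1,c'_2$ at those ports. This involution preserves the law of $(X_N,x_1,x_2)$. Primes will denote objects on the switched manifold.

For $\varphi$ smooth before the switch and $\varphi'$ smooth after it, put
$$b(\varphi',\varphi)=\omega(\varphi'_1-\varphi'_2,\ \varphi_1-\varphi_2),$$
where subscripts denote data at the two seams. Viewed on $X'_N$, the function $G_N\chi$ has jumps, and subtracting their layer potentials gives $G'_N\chi$. Thus, for test functions vanishing near these seams,
$$G'_N(\chi',\chi)-G_N(\chi',\chi)=-b(G'_N\chi',G_N\chi).\tag{11}$$
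The same identity holds for $X^{(2)}$, whose switch is again two copies of $X$.

**Proposition 6.** If $\eta_N\le\delta_N$ and $N\eta_N\to\infty$, then $D_N(E_N+i\eta_N)\to0$ in probability.

*Proof.* By (4) and Lemma 5, the blocks between different uniform sheets tend to zero. This holds at any scale in $[\eta_N,\delta_N]$ chosen independently of those sheets. It remains to treat a diagonal block.

**Step 1: a stopping scale.** Fix $\chi$ in $B_o$ with $|\chi|=1$. Let $\phi(t)=t/(1+t)$ and
$$\mathsf m(\eta)=\frac1N\sum_x\phi\big(\operatorname{Im}G_N(E_N+i\eta)(\chi_x,\chi_x)\big).$$
Let $\mathsf a$ be independent and uniform on $[\frac18,\frac14]$. Run down through the scales $2^l\eta_N\le\delta_N$, $l\ge0$. Let $\eta_*$ be the first scale with $|\mathsf m-\frac12|>\mathsf a$, or $\eta_N$ if there is none.

At the top scale $\mathsf m\to\frac12$. Halving $\eta$ changes $\operatorname{Im}G_N$ by at most a factor of two. Hence $\mathsf m(\eta_*)\ge\frac18$ with probability tending to one.

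By (11), (5) and Lemma 5, the variable $\sup_\eta N\eta\,|\mathsf m(\eta)-\mathsf m'(\eta)|$ is tight. So the sum of $|\mathsf m-\mathsf m'|$ over our scales tends to zero in probability. Since $\mathsf a$ has bounded density, $\eta_*=\eta'_*$ with probability tending to one.

Pass to a joint subsequential limit at $z_*=E_N+i\eta_*$. Let $\nu$ be the limit of the empirical law of $D_N(z_*)$ over sheets. It is a random $\Gamma$-invariant measure. The limits $D_1,D_2$ at $x_1,x_2$ are independent samples from $\nu$. Let $D'$ be the limit at $x_1$ after the switch.

**Step 2: the imaginary part.** Let $\psi_N$ be the centred Gaussian field whose covariance is $\operatorname{Im}G_N(z_*)$, restricted to the spectral window $|\lambda-E|\le\delta_N^{1/4}$. The discarded operator has norm $O(\delta_N^{1/2})$, and $\|\psi_N\|^2/N$ is tight.

The values of $\psi_N$ near two uniform sheets are asymptotically independent given $X_N$ and $z_*$. So its empirical law converges to the $\nu$-mixture of Gaussian measures with covariance $\Phi+\operatorname{Im}D$. By Proposition 4, this mixture is Gaussian with some covariance $\mathsf c\,\Phi$. A mixture of centred normal laws is normal only if the variance is constant. Hence
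$$\Phi+\operatorname{Im}D=\mathsf c\,\Phi\qquad\nu\text{-almost surely}.$$
Now $\phi(\mathsf c)=\lim\mathsf m(\eta_*)$. So $\mathsf c>0$, and the constant is the same after the switch.

**Step 3: the real part.** Put $P_i=P+\widehat D_i$ and $P'=P+\widehat D'$. On $X_N$, a solution off $c_1\cup c_2$ is the sum of the layer potentials of its jumps. Apply this to the layer potential of $a$ at $c'_1$ in $X'_N$.

In the limit its data at $c'_2$ vanish. Its jumps at $c_1,c_2$ are therefore $(1-P')a$ and $P'a$, and its data on their $+$ sides are $0$ and $P'a$. This gives the first two of the identities
$$P_1(1-P')=0,\qquad P_2P'=P',\qquad P'(1-P_1)=0.$$
The third follows by exchanging the two manifolds.

Hence $P_1^2=P_1P'P_1=P_1P'=P_1$, and likewise $P_2^2=P_2$. It follows that
$$P_1(P_1-P')=0,\qquad(1-P_2)(P_2-P')=0.$$
By Step 2, the three operators $P_1,P_2,P'$ all have imaginary part $\mathsf c\,\Sigma$, so their differences are real. Taking imaginary parts gives $\Sigma P_1=\Sigma P'=\Sigma P_2$. Since $D_1,D_2$ are independent samples, $\Sigma\widehat D$ is $\nu$-almost surely constant.

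Choose real $a$ with $\Sigma^2a\ne0$. Then $\ell=\omega(\Sigma a,\cdot)$ is nonzero in $H$. The solution $D(\ell,\cdot)$ has $\nu$-almost surely constant Cauchy data, so it is itself $\nu$-almost surely constant, by unique continuation. Invariance of $\nu$ now gives $D(gq)=D(q)$ almost surely, for $g\in\Gamma$ and for $q$ the symmetrised product of any translate of $\ell$ with any test function.

By (10), the map $q\mapsto D(q)$ extends to the symmetric trace class of $H$, continuously in probability. By (1), the translates of $\ell$ span a dense subspace of $H$. So $D(gq-q)=0$ for all $q$ and $g$. By (1) and the Hahn–Banach theorem, these differences span a dense subspace of the operators of trace zero. Therefore $D=\kappa\Phi$ for a random scalar $\kappa$.

Finally, $P+\kappa\Sigma$ is a projection. By (2), this means $\kappa(\kappa+2i)\Sigma^2=0$. Since $1+\operatorname{Im}\kappa=\mathsf c>0$, we get $\kappa=0$. Thus $D_N(z_*)\to0$ and $\mathsf m(\eta_*)\to\frac12$. The latter forces $\eta_*=\eta_N$ with probability tending to one. ∎

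## 5. Proof of Theorem 1

### The microscopic limit

Write $\rho=\rho(E)$, $x_\alpha=N\rho(\lambda_\alpha-E_N)$ and $z=E_N+\zeta/(N\rho)$. Let $g_\alpha$ be $\sqrt{\pi\rho}\,\psi_\alpha$ read on $X^{(m)}$. Then
$$G_N(z)=\frac1\pi\sum_\alpha\frac{g_\alpha\otimes g_\alpha}{x_\alpha-\zeta}.$$
By energy averaging, the mean number of points $x_\alpha$ in an interval tends to its length. For each test function we also have
$$\limsup_N\ \mathbb E\sum_{|x_\alpha|>R}\frac{\langle g_\alpha,\chi\rangle^2}{x_\alpha^2}\le\frac CR.\tag{12}$$
Indeed, the inner part of the spectral measure in Lemma 5 has mass $O(\delta_N)$ and contributes $O(1/R)$. The outer part contributes $O(1/(N\delta_N^2))$.

Pass to a subsequence along which the points, their marks and $D_N$ converge jointly in law. Call the limiting point process $\xi$, and put $K(\zeta)=D(\zeta)+i\Phi$. Thus $K$ is the limit of $G_N-\operatorname{Re}G$. The limit is stationary under real shifts, and $\xi$ has intensity at most one. By Proposition 6,
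$$K(iL)\to i\Phi\quad\text{in probability as }L\to\infty.\tag{13}$$

Apply Proposition 4 to the $r$ eigenfunctions nearest $E_N$, for every $r$. Conditionally on $\xi$ and a random matrix $\mathsf C$, the marks are Gaussian with covariance $\mathsf C_{\alpha\beta}\Phi$. By orthogonality and Fatou's lemma, $\mathsf C\le1$. By (12),
$$\operatorname{Im}K(\zeta)=\frac1\pi\sum_\alpha\frac{\operatorname{Im}\zeta}{|x_\alpha-\zeta|^2}\,g_\alpha\otimes g_\alpha.\tag{14}$$

Take expectations at $\zeta=iL$ and use (13) with Fatou's lemma. The stationary measure $\sum\mathsf C_{\alpha\alpha}\delta_{x_\alpha}$ then has intensity at least one. So all $\mathsf C_{\alpha\alpha}=1$, and $\mathsf C$ is the identity. Given $\xi$, the marks are therefore independent isonormal Gaussian processes on $H^{\oplus m}$. Also $\xi$ is almost surely infinite, by (13) and (14).

By (12) again, $K(\zeta)-K(iL)$ is given by its convergent spectral sum. Letting $L\to\infty$ gives
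$$K(\zeta)=\mathsf s(\zeta)\Phi+\frac1\pi\sum_\alpha\frac{g_\alpha\otimes g_\alpha-\Phi}{x_\alpha-\zeta},\tag{15}$$
where
$$\mathsf s(\zeta)=i+\lim_{L\to\infty}\frac1\pi\sum_\alpha\Big(\frac1{x_\alpha-\zeta}-\frac1{x_\alpha-iL}\Big).$$
This limit exists in probability and depends only on $\xi$. The series in (15) converges in $L^2$ given $\xi$, on any pair of vectors of $H^{\oplus m}$. Almost surely $\xi$ has no point at $0$, so the convergence of $G_N-\operatorname{Re}G$ to (15) also holds at $\zeta=0$.

Let $K_n(\zeta)$ be the matrix of (15) on $n$ orthonormal vectors. Its law depends neither on the vectors nor on $m$. Put $S_n=(K_n-i)(K_n+i)^{-1}$.

**Proposition 7.** For $n\ge3$, the matrix $S_n(0)$ has the law of the circular orthogonal ensemble (COE).

*Proof.* **Step 1: the switch is a unitary map.** Take $m=2$. Let $\mathcal H=H^{\oplus2}$, and let $\mathcal H'$ be its switched counterpart.

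View a solution $\varphi$ on $X^{(2)}$ on the switched manifold, and subtract the layer potentials of its jumps. This gives a solution $U\varphi$, with
$$\langle\chi',U\varphi\rangle=\langle\chi',\varphi\rangle-b(G'\chi',\varphi),\qquad\langle\chi,U^{-1}\varphi'\rangle=\langle\chi,\varphi'\rangle+b(\varphi',G\chi).$$
The second formula is the same construction in reverse. It inverts $U$ because a layer potential on one manifold is the sum of the layer potentials of its jumps on the other. That holds for $\operatorname{Im}z>0$ by uniqueness in $L^2$, and at $E$ by continuity.

Let $A$ be the transpose of $U$, acting on complex test functionals. Suppose $G+D$ and $G'+D'$ satisfy (11). Subtracting (11) for $G$ and $G'$ gives
$$D'(\chi',A^{-1}\chi)-D(A\chi',\chi)=-b(D'\chi',D\chi).\tag{16}$$
This applies to our limits, taken jointly before and after the switch. By complex conjugation it also applies to $D=-2i\Phi$ and $D'=-2i\Phi'$. From the definition of $U$,
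$$\Phi((\operatorname{Im}A)\chi',\chi)=-b(\Phi'\chi',\Phi\chi).\tag{17}$$
These last two facts give $\Phi'(\chi',A^{-1}\chi)=\Phi(\bar A\chi',\chi)$. So $A$ extends to a unitary map $\mathcal H'_{\mathbb C}\to\mathcal H_{\mathbb C}$.

Taking Cauchy data of waves is a Hilbert–Schmidt map. Hence $\operatorname{Im}A$ is trace class, by (17). It is nonzero by Lemma 3.

The symmetric unitary $A^TA$ differs from $1$ by a compact operator. It therefore has a real orthonormal eigenbasis $e'_l$, with eigenvalues $e^{2i\theta_l}$. The vectors $e_l=e^{-i\theta_l}Ae'_l$ form a real orthonormal basis of $\mathcal H$. We have $0<\sum|\sin\theta_l|<\infty$ and $\mathcal H$ is infinite dimensional. So we may label the bases so that $\theta_1-\theta_2\notin\pi\mathbb Z$.

**Step 2: $K$ determines $K'$.** Fix $\operatorname{Im}\zeta>0$, and write $K$ and $K'$ as arrays in these bases. They have the same law, by (15).

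Expand $D\chi$ and $D'\chi'$ in the bases. By (15), the expansions converge in probability as Cauchy data. Then (16) and (17) give
$$D'e^{-i\theta}-e^{i\theta}D=D'(\sin\theta)D,$$
where $\theta$ is the diagonal matrix of the $\theta_l$. Substituting $D=K-i$ and $D'=K'-i$, this becomes
$$K'(\cos\theta-\sin\theta\,K)=\cos\theta\,K+\sin\theta.\tag{18}$$

Take the summable weights $w_l=|\sin\theta_l|+2^{-l}$. The entries of $K$ have bounded conditional second moments. So $K$ is almost surely a Hilbert–Schmidt map $\ell^2(1/w)\to\ell^2(w)$, and the same is true of $K'$. Put
$$R_\theta(v,p)=(\cos\theta\,v-\sin\theta\,p,\ \sin\theta\,v+\cos\theta\,p).$$
The transpose of (18) says that, for finitely supported $p$, the vector $v=K'p$ satisfies
$$v\in\ell^2(w),\qquad R_\theta(v,p)\in\{(Kq,q):q\in\ell^2(1/w)\}.\tag{19}$$

Almost surely, (19) has at most one solution $v$. Indeed, let $p=0$ and $q=\sin\theta\,v$. Then $\bar q^{\,T}Kq=\sum_l\sin\theta_l\cos\theta_l|v_l|^2$ is real. By (14), $q$ annihilates every $g_\alpha$. Infinitely many independent $g_\alpha$ almost surely span a dense subspace of $\ell^2(w)$, so $q=0$. Then $\cos\theta\,v=0$ as well, and $v=0$.

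**Step 3: a symmetry of finite rank.** Let $\tilde\theta$ be $\theta$ with its first two entries exchanged. The law of $K$ is invariant under this exchange. So (19), with $\tilde\theta$ in place of $\theta$, defines an array $K''$ that also has the law of $K$.

Put $\varphi=\theta-\tilde\theta$, which has only two nonzero entries. Since $R_\theta=R_{\tilde\theta}R_\varphi$, uniqueness shows that $R_\varphi$ maps the graph of $K'_n$ onto the graph of $K''_n$. The map $R_\varphi$ multiplies $v\pm ip$ by $e^{\pm i\varphi}$. Hence $S''_n=e^{-i\varphi}S'_ne^{-i\varphi}$.

Consider the closed group of those $V\in SU(n)$ for which $VS_nV^T$ has the law of $S_n$. It contains $SO(n)$, by (15), and it contains $e^{-i\varphi}$. Conjugating the generator of rotations in coordinates $1,3$ by $e^{-i\varphi}$ gives a non-real matrix. So the Lie algebra of this group strictly contains $\mathfrak{so}(n)$. The quotient $\mathfrak{su}(n)/\mathfrak{so}(n)$ is irreducible under $SO(n)$, so the group is $SU(n)$. By continuity, the same holds at $\zeta=0$.

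**Step 4: the determinant.** For $l\ge1$, the function $\mathbb E\det S_n(\zeta)^l$ is holomorphic and invariant under real shifts, hence constant. By (13), it is zero. So $\det S_n(0)$ is uniform on the circle. The group $SU(n)$ acts transitively on the symmetric unitary matrices of a given determinant. Therefore $S_n(0)$ is COE. ∎

### Conclusion

The inverse Cayley transform of the COE has density $\propto\det(1+K^2)^{-(n+1)/2}$, and its diagonal blocks are again Cauchy [Br]. This identifies the law of $K_m(0)$ for every $m$.

To identify $\xi$, consider $\pi K_n(0)/n$ in (15). Given $\xi$, the terms with $|x_\alpha|>R$ have mean square Hilbert–Schmidt norm at most $2\sum_{|x_\alpha|>R}x_\alpha^{-2}$. The finitely many remaining vectors $g_\alpha/\sqrt n\in\mathbb R^n$ become orthonormal as $n\to\infty$, and the remaining multiples of the identity tend to zero. So the reciprocals of the eigenvalues of $\pi K_n(0)/n$ converge to $\xi$ as a point process.

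These reciprocals are $-(n/\pi)\tan(\phi_i/2)$, where the $\phi_i$ are the eigenangles of a COE matrix. They converge in law to $\mathrm{Sine}_1$. Thus $\xi$ is $\mathrm{Sine}_1$ along every subsequence.

Next consider the law of $\xi_N(E_N)$ given $X_N$. Any limit of it is a random stationary law whose mean is $\mathrm{Sine}_1$. The process $\mathrm{Sine}_1$ is ergodic, since its Pfaffian kernel decays, so it is extreme among stationary laws. The conditional law therefore converges in probability to $\mathrm{Sine}_1$.

This proves (a), (b) and (c) for the windows $[E-\delta_N,E+\delta_N]$. If $E$ is uniform in $J$, then the law of $E_N$ is within $o(1)$ of uniform in total variation. Integrating over $E$ completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

### A criterion for regularity

Let $\mathcal N(z)=(\mathcal N_{pq})$ be the Dirichlet-to-Neumann map of $B$. Its blocks with $p\ne q$ are smoothing. Let $\mathcal N^{(p)}$ be its restriction to the ports $q\ne-p$.

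The Dirichlet-to-Neumann maps $\Lambda_p$ of the branches of $X$ attached at the ports $p$ satisfy
$$\Lambda_p=\mathcal N_{-p,-p}+\sum_{q\ne-p}\mathcal N_{-p,q}T_{qp},\qquad(T_{qp})_q=-\Big(\mathcal N^{(p)}+\bigoplus_{q\ne-p}\Lambda_q\Big)^{-1}(\mathcal N_{q,-p})_q.\tag{20}$$
The Hilbert–Schmidt operators $T_{qp}$ carry Dirichlet data one sheet outward. Write $T_w$ for their product along a path $w$.

On tuples of bounded operators $H^{1/2}\to H^{-1/2}$, define the compact maps
$$\Theta(Y)_p=\sum_qT_{qp}^*Y_qT_{qp},\qquad\Theta'(Y)_p=\sum_qT_{qp}^TY_qT_{qp}.$$
At a symmetric $\Lambda$, the map $\Theta'$ is the derivative of the right side of (20).

**Lemma 8.** Let $E$ be real, and neither an eigenvalue of $M$ nor a Dirichlet eigenvalue of $B$. Suppose (20) has a symmetric solution at $E$, with $\operatorname{Im}\Lambda\ne0$, such that:

1. $\mathcal N+\bigoplus\Lambda_p$ and $1-\Theta'$ are invertible;
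2. $1$ is an algebraically simple eigenvalue of $\Theta$, and the rest of its spectrum lies in the open unit disc;
3. $\|T_w\|\le C\vartheta^{|w|}$ for some $\vartheta<1$.

Then $E$ is regular. The hypotheses on $\Lambda$ persist under small real symmetric perturbations of $\mathcal N$.

*Proof.* When $\mathcal N$ is self-adjoint, (20) gives $\Theta(\operatorname{Im}\Lambda)=\operatorname{Im}\Lambda$, where $\operatorname{Im}\Lambda=(\Lambda-\Lambda^*)/2i$. So the leading eigenvalue of $\Theta$ stays equal to $1$ under such perturbations. With the implicit function theorem, this proves persistence.

Let $Q$ act in each sheet as the projection onto a fixed complex test function. Replace $\Delta$ by $\Delta+\tau Q$. The solution continues holomorphically to $(z,\tau)$ near $(E,0)$. The leading eigenvalue $r(z,\tau)$ of $\Theta$ is real analytic and equals $1$ for real parameters. Hence
$$r=1-\alpha\operatorname{Im}z+\beta\operatorname{Im}\tau+O(|z-E|^2+|\tau|^2).$$

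For $\tau=0$, Green's formula gives $(1-\Theta)(-\operatorname{Im}\Lambda)=(\operatorname{Im}z)\,\mathcal M$. Here $\mathcal M$ is the strictly positive form given by the squared $L^2$ norm of the solution on the first sheet. The leading left eigenvector of $\Theta$ is a positive trace class tuple, by the Krein–Rutman theorem and compactness. Pairing with it shows that $\alpha\ne0$. Replacing $\Lambda$ by $\bar\Lambda$ if necessary, we have $\alpha>0$.

For a source in $B_o$, solve in $B_o$ using $(\mathcal N+\bigoplus\Lambda_p)^{-1}$ and extend outward by the $T_w$. Since the $T_{qp}$ are Hilbert–Schmidt, $\sum_{|w|=l}\|T_w\|^2\le Cr^l$.

When $r<1$, Haagerup's inequality shows that this construction gives a right inverse of $\Delta+\tau Q-z$ in every tempered representation, of norm at most $C(1-r)^{-2}$. In particular it gives $G(z)$ for $\tau=0$ and $\operatorname{Im}z>0$. The restriction of $G(E)$ to $\partial B_o$ is $(\mathcal N+\bigoplus\Lambda_p)^{-1}$, which is not real. This proves (R1) and (R2).

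For (R3), let $u$ be a tempered equivariant solution of norm one. Put $\kappa=\beta/\alpha$ and
$$h(\tau)=\big(u,(\Delta+\tau(Q-\kappa)-E-i\eta)^{-1}u\big).$$
For complex $|\tau|\le\sqrt\eta/C$ we have $r\le1-\alpha\eta/2$. So $h$ is holomorphic on that disc and bounded by $C\eta^{-2}$. On the real diameter it is bounded by $\eta^{-1}$. The two-constants theorem bounds it by $C\eta^{-5/4}$ on a proportionally smaller disc. Thus
$$\eta^{-2}|(u,Qu)-\kappa|=|h'(0)|\le C\eta^{-7/4}.$$
Letting $\eta\to0$ gives $(u,Qu)=\kappa$, whatever $u$ is. As $Q$ varies, this determines the covariance on $B_o\times B_o$, and hence everywhere by unique continuation. The kernel $\operatorname{Im}G(E)$ is the covariance of one such solution, so (R3) follows. ∎

### Proof of Theorem 2(a)

We use Brooks's theorem [Bk]: a regular cover of a closed manifold has spectral bottom zero exactly when its deck group is amenable. Thus $\lambda_*>0$. Also $\lambda_*$ lies strictly below the Dirichlet spectrum of $B$.

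**The Green function is finite at $\lambda_*$.** Suppose instead that $G(z)\chi$ blows up as $z\uparrow\lambda_*$, for some $\chi\ge0$ in $B_o$. By Harnack's inequality, a normalised subsequence converges to a positive solution $h$ on $X$.

Scale any other positive solution $h'$ so that $h'\ge h$ on $B_o$, with equality somewhere. The maximum principle for $z<\lambda_*$ gives $h'\ge h$ everywhere. The strong maximum principle then gives $h'=h$.

So $\Gamma$ acts on $h$ by a character, and $h$ descends to the $\mathbb Z^k$-cover of $M$. That cover then has spectral bottom at least $\lambda_*>0$, contradicting Brooks's theorem.

It follows that $(\mathcal N+\bigoplus\Lambda_p)^{-1}$, the restriction of $G(z)$ to $\partial B_o$, increases to a bounded invertible limit. Hence $\Lambda(z)$ converges to a real solution $\Lambda_*$ of (20), and $\mathcal N+\bigoplus\Lambda_{*,p}$ is positive definite.

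**The transfer operators at $\lambda_*$.** The $T_{qp}$ have smooth strictly positive kernels, by Hopf's lemma. By the Perron–Jentzsch theorem, $\Theta=\Theta'$ has a simple dominant eigenvalue. Its right eigenvector $Y$ and its left eigenvector have positive kernels.

This eigenvalue is at most $1$, because the extended solutions lie in $L^2$ for $z<\lambda_*$. If it were less than $1$, the implicit function theorem would continue $G(z)$ analytically across $\lambda_*$. That is impossible, so the eigenvalue is $1$.

The numbers $\langle T_w1,YT_w1\rangle$ are comparable to $\|T_w\|^2$. Each is the sum of the corresponding numbers for the $2k-1$ extensions of $w$, and these summands are mutually comparable. So they decay exponentially, which is hypothesis 3.

**Continuation past $\lambda_*$.** The $z$-derivative of the right side of (20) is $-\mathcal M$. Its second derivative in the direction $Y$ is
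$$-2\,T^TY\Big(\mathcal N^{(p)}+\bigoplus\Lambda_q\Big)^{-1}YT.$$
Both have negative kernels, so both pair negatively with the left eigenvector. By Lyapunov–Schmidt reduction, the solutions near $(\lambda_*,\Lambda_*)$ form an analytic curve of symmetric tuples,
$$\Lambda=\Lambda_*+tY+O(t^2),\qquad z=\lambda_*-at^2+O(t^3),\qquad a>0.$$

For real $z=E$ slightly above $\lambda_*$, the parameter $t$ is nearly imaginary, so $\operatorname{Im}\Lambda\ne0$. The operator $1-\Theta'$ is invertible because $dz/dt\ne0$. Hypothesis 2 holds by perturbation, since $\Theta$ fixes $\operatorname{Im}\Lambda$. The remaining conditions are open, and the spectrum of $M$ is discrete. Lemma 8 applies. ∎

### Proof of Theorem 2(b)

Let $B_\ell$ be the hyperbolic four-holed sphere with geodesic boundaries of length $\ell$ and tetrahedral symmetry group $A_4$. Gluing its boundaries in pairs gives a surface $M_\ell$ of genus two. As $\ell\to0$, the thick part of $B_\ell$ converges smoothly to that of the modular surface of level three, which has four cusps.

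Write $E=\frac14+r^2$. The group $A_4$ is doubly transitive on the cusps. So the scattering matrix is scalar on constant vectors and scalar on their complement. Its off-diagonal entry is a nonzero meromorphic function [Iw]. After excluding a discrete set of $E$, the two eigenvalues are distinct and there is no cusp form at $E$.

**The limit of $\mathcal N$.** Each half-collar has metric $dy^2+\ell^2\cosh^2y\,dt^2$, with $t\in\mathbb R/\mathbb Z$ and $0\le y\le L$. We fix $\ell\cosh L$ at a small constant below $2\pi/\sqrt E$, and separate variables.

On each Fourier mode $n\ne0$ the equation is coercive, and the coupling between the two ends is exponentially small in $|n|/\ell$. The conormal Dirichlet-to-Neumann map tends to $2\pi|n|$ at $y=0$. At $y=L$ it tends to that of the decaying solution in a cusp. The relative errors are uniform in $n$.

On the constant mode $f$, the function $F=(\ell\cosh y)^{1/2}f$ satisfies
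$$F''+\Big(r^2-\frac1{4\cosh^2y}\Big)F=0.$$

On the limiting thick part, prescribe the incoming amplitudes of the constant modes and require the other modes to decay. Since there is no cusp form, this elliptic problem is uniquely solvable, and so it is stable under the perturbations just described. In the two symmetry types we therefore have, near $y=L$,
$$F\propto\cos(r(y-L)+\phi_i)+o(1),\qquad\phi_1\ne\phi_2\pmod\pi.$$

Let $h(\phi)=-F'(0)/F(0)$ for the solution asymptotic to $\cos(ry+\phi)$. This is a monotone bijection $\mathbb R/\pi\mathbb Z\to\mathbb R\cup\{\infty\}$. Between consecutive poles, the function $\phi\mapsto h(\phi_1-\phi)+h(\phi_2-\phi)$ takes every real value. Choose $\phi$ where it vanishes. The two terms are then $2a$ and $-2a$, with $a\ne0$.

Let $\ell\to0$ with $rL\equiv\phi\pmod\pi$, and use $F$ as the coordinate on the constant modes. This rescaling preserves (20). Then $E$ is eventually not a Dirichlet eigenvalue, and $\mathcal N$ converges in operator norm. The limit is $2\pi|n|$ on the nonconstant modes and $a(\mathbf 1\mathbf 1^T-2)$ on the four constant modes.

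The limiting form is nondegenerate on data that agree on the glued ports. So $E$ is eventually not an eigenvalue of $M_\ell$.

**Solving the limiting equation.** Equation (20) has the solution $\Lambda_p=2\pi|n|$ on the nonconstant modes and $\Lambda_p=a(-1+i\sqrt3)$ on the constant mode. Each $T_{qp}$ is $i/\sqrt3$ times the projection onto constants.

The matrix $(\mathbf 1_{q\ne-p})$ has eigenvalues $3,1,1,-1$. So the nonzero eigenvalues of $\Theta$ are $1,\frac13,\frac13,-\frac13$, and those of $\Theta'$ are their negatives. The operator $\mathcal N+\bigoplus\Lambda_p$ is invertible, because $\Lambda_p$ is non-real on the constant mode.

All hypotheses of Lemma 8 hold in the limit. By persistence they hold for all small $\ell$ in our sequence. ∎
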